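# Purely Infinite Simple Free Product $C^*$-algebras and Their von Neumann Algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study reduced free products of countably many separable nuclear $C^*$-algebras, with respect to arbitrary states that are faithful on their G.N.S. von Neumann algebras. We prove that:

1. the compressions of such a free product to small corners of its von Neumann algebra are uniformly close to nuclear maps;
2. two such free products, if purely infinite and simple, are isomorphic exactly when they are unitally $KK$-equivalent and their von Neumann algebras are isomorphic;
3. in that case every isomorphism of the von Neumann algebras restricts, after an inner perturbation, to an isomorphism of the $C^*$-algebras.

## Introduction

We classify the purely infinite simple reduced free products of nuclear $C^*$-algebras, for states that remain faithful on the weak closures. Dykema and Rørdam [DR] showed that free products are a source of purely infinite simple $C^*$-algebras; for faithful states see [D1] and [Ro]. They also used a full type III factor to show that a purely infinite simple algebra need not absorb $\mathcal O_\infty$, so that the classification of Kirchberg and Phillips (see [Ga]) cannot extend to all such algebras. We show that, for our free products, the ambient factor is the only invariant that has to be added to $KK$-theory (Theorem 3.1). Nothing is assumed about the modular groups of the states, and the UCT is not needed.

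The closest earlier work concerns traces. Hirshberg and Phillips [HP] proved isomorphism theorems for infinite tracial free products, and raised the question of a classification in the purely infinite case. Elliott, Li and Niu [ELN] classified a large class of tracial free products of nuclear UCT algebras by the Elliott invariant. Their algebras all generate $L(\mathbb F_\infty)$. Here the factors vary, and we start from an arbitrary isomorphism between them. We do not classify the factors themselves, and we do not treat the non-faithful states of [DR, §3].

In §1 we isolate a property of a weakly dense subalgebra of a von Neumann algebra, nuclearity at infinity. We prove that purely infinite simple subalgebras with this property are, under mild hypotheses, unitarily conjugate as soon as they are unitally $KK$-equivalent. The method follows Schafhauser's use of the trace-kernel extension [Sc], with strongly null sequences in place of the trace kernel.

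The main work is to show that free products are nuclear at infinity. In §2 we prove that a vector which witnesses a failure of nuclearity has bounded relative entropy, with a uniform bound. In §3 we combine this with the deformation of Ioana, Peterson and Popa [IPP] and the inequalities of Ricard and Xu [RX]. The use of entropy was suggested by results on sparse factor-of-i.i.d. sets in probability [CHV], and the iteration in §2 is of Doeblin–Fortet type.

## §1. Unitary conjugacy of dense $C^*$-subalgebras

Let $M\subseteq B(H)$ be a von Neumann algebra with separable predual and a cyclic and separating unit vector $\Omega$. Let $\varphi$ be the vector state. A bounded sequence $(x_n)$ in $M$ is *small* if $x_n^*\to0$ strongly, that is, if $\varphi(x_nx_n^*)\to0$.

Let $a=(a_1,\dots,a_k)$ be a tuple of self-adjoint elements of $M$. A *test* for $a$ is a pair $(K,y)$, where $K$ carries a normal unital representation of $M$ and $y_1,\dots,y_k\in B(K)$ are self-adjoint contractions commuting with $M$, such that
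$$\sum_j a_j\otimes y_j\le0\quad\text{in }M\otimes_{\min}B(K).$$
For another self-adjoint tuple $m$ put
$$\delta_a(m)=\sup\Big\{\sum_j\langle m_jy_j\eta,\eta\rangle : (K,y)\text{ a test for }a,\ \eta\in K,\ \|\eta\|\le1\Big\}.$$
The function $\delta_a$ is subadditive and Lipschitz, and $\delta_a(x^*mx)\le\|x\|^2\delta_a(m)$. If $\sigma$ is completely positive (c.p.), a test for $a$ is a test for $\sigma(a)$, so $\delta_a\le\delta_{\sigma(a)}$.

**Definition 1.1.** A separable, unital, weakly dense $C^*$-subalgebra $A\subseteq M$ is *nuclear at infinity* if the following hold.

- **(N1)** There are unital c.p. maps $\Lambda_n:M\to A$, converging pointwise to the identity in norm on $A$ and strongly on $M$, such that $f\circ\Lambda_n$ is normal for all $f\in A^*$.
- **(N2)** $\delta_a(x_n^*ax_n)\to0$ for every self-adjoint tuple $a$ in $A$ and every small sequence $(x_n)$.

**Theorem 1.2.** *Let $A,B\subseteq M$ be nuclear at infinity, exact, $K$-nuclear, purely infinite and simple. Let $\kappa\in KK(A,B)$ be invertible, with $\kappa_*[1]=[1]$. Then there is a unitary $U\in M$ with $UAU^*=B$ such that $\operatorname{Ad}U:A\to B$ induces $\kappa_*$ on $K$-theory.*

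We keep these hypotheses for the rest of the section. $K$-nuclearity implies $KK_{\rm nuc}(A,\cdot)=KK(A,\cdot)$ [Sk], so the following known results apply. Let $D$ be a unital $C^*$-algebra and $X$ a countably generated Hilbert $D$-module. Let $\pi$ be the representation of $A$ on $H\otimes\ell^2\otimes D$, and $0$ the zero representation on $\ell^2\otimes D$. A c.p. map $\sigma:A\to\mathcal L(X)$ is *weakly nuclear* if $\langle x,\sigma(\cdot)x\rangle$ is nuclear for all $x\in X$.

- **(K1)** Let $\sigma:A\to\mathcal L(X)$ be a weakly nuclear c.p. contraction, multiplicative modulo $\mathcal K(X)$, whose class in $KK^1(A,D)$ is zero. Then $\sigma\oplus\pi\oplus0$ agrees modulo compacts with a weakly nuclear $*$-homomorphism. (See [Sk] and the absorption theorem of [Ka].)
- **(K2)** Let $\Phi,\Psi:A\to\mathcal L(X)$ be weakly nuclear unital $*$-homomorphisms that agree modulo compacts and define the zero class in $KK(A,D)$. Then $\Phi\oplus\pi$ and $\Psi\oplus\pi$ are approximately unitarily equivalent, by unitaries of the form $1+{}$compact [DE].
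- **(K3)** If $D$ is properly infinite, every element of $KK(A,D)$ is the class of a nuclear $*$-homomorphism $A\to D$ (Kirchberg; see [Ga, Theorem A]).

Write $B_\infty=\ell^\infty(B)/c_0(B)$, and $\iota:B\to B_\infty$ for the inclusion. We represent a c.p. map $\theta:A\to B_\infty$ by a sequence of self-adjoint linear maps $\theta_n:A\to B$.

**Lemma 1.3.** *Let $a$ and $b$ be self-adjoint $k$-tuples in $A$ and $B$. The infimum of $\max_j\|b_j-\nu(a_j)\|$, over the c.p. maps $\nu:A\to B$ factoring through a matrix algebra, is at most $\delta_a(b)$.*

*A c.p. map $\theta:A\to B_\infty$ is nuclear if and only if $\delta_a(\theta_n(a))\to0$ for all $a$. It suffices to check the initial segments of a dense sequence in $A_{\rm sa}$ that begins with $1$.*

*Proof.* Let $d$ be the infimum. The tuples $\nu(a)$ form a convex cone. So there are hermitian $f_j\in B^*$ with $\sum\|f_j\|\le1$, $\sum f_j(b_j)=d$, and $\sum f_j(\nu(a_j))\le0$ for all $\nu$. In the G.N.S. representation of $\sum(f_j^++f_j^-)$ we have $f_j=\langle\,\cdot\,y_j\xi,\xi\rangle$, with self-adjoint contractions $y_j$ in the commutant.

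The maps $\nu=\sum_{l,m}\langle\,\cdot\,\eta_m,\eta_l\rangle c_l^*c_m$, for $\eta_l\in H$ and $c_l\in B$, show that $\sum a_j\otimes y_j\le0$ in the minimal tensor product. Let $C=C^*(1,y)$, and let $\Lambda_n:M\to B$ be as in (N1). The G.N.S. representation of the positive functional $m\otimes c\mapsto\langle\Lambda_n(m)c\xi,\xi\rangle$ on $M\odot C$ is a test for $a$. Hence $\delta_a(b)\ge\lim_n\sum_jf_j(\Lambda_n(b_j))=d$.

Since $A$ is exact, a bounded sequence of nuclear c.p. maps $A\to B$ defines a nuclear map $A\to\ell^\infty(B)$. This gives the sufficiency of the condition on $\theta$. For necessity, lift c.p. maps $M_p(\mathbb C)\to B_\infty$ and note that $\delta_a(\nu(a))=0$ when $\nu$ factors through a matrix algebra. ∎

Let $\mathcal N\subseteq B_\infty$ be the $C^*$-algebra of classes of $*$-strongly convergent sequences. Let $\mathcal J$ be the kernel of $\lim:\mathcal N\to M$; it is hereditary in $B_\infty$. A *lift* is a c.p. contraction $\sigma:A\to\mathcal N$ with $\lim\sigma(a)=a$ for all $a$.

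A lift is *good* if $x^*\sigma(\cdot)x$ is nuclear whenever $x\in B_\infty$ and $xx^*\in\mathcal J$. By Lemma 1.3 and Kaplansky's density theorem, this holds if and only if $\delta_a(x_n^*\sigma_n(a)x_n)\to0$ for all $a$ and all small sequences in $M$. In particular, a subsequence of a good lift is good.

**Lemma 1.4.** *There are a good lift $\sigma$ and a projection $f=(f_n)\in\mathcal J$, with all $f_n\ne0$, such that $f\sigma(A)=0$.*

*Proof.* Let $\tau_n:A\to B$ be the restrictions of the maps in (N1) for $B$. Consider the $C^*$-subalgebra of $\ell^\infty(M)$ generated by $A$ and the sequences $(\tau_n(a))$, and its ideal of $*$-strongly null sequences. A quasi-central approximate unit and a diagonal argument give positive contractions $g_n\in M$, tending strongly to $0$, with
$$\|[g_n,a]\|\to0,\qquad \|(1-g_n)(\tau_n(a)-a)\|\to0\qquad(a\in A).$$
Replacing $g_n$ by $(g_n-\varphi(g_n)^{1/2})_+$, we may assume that the support projections of the $g_n$ also tend strongly to $0$. We have
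$$\big\|\tau_n(a)-(1-g_n)^{1/2}a(1-g_n)^{1/2}-g_n^{1/2}\tau_n(a)g_n^{1/2}\big\|\to0.\tag{1}$$

Fix a dense sequence as in Lemma 1.3. By (N2) for $B$ there is $\varepsilon_n>0$ such that $\delta_a(x^*\tau_n(a)x)<1/n$ for each of the first $n$ initial segments $a$ and each contraction $x\in M$ with $\|x^*\Omega\|<\varepsilon_n$. Since $B$ has real rank zero, we can approximate the support of $g_n$ strongly by projections in $B$. This gives projections $f_n\in B$ with
$$\varphi(f_n)\to0,\qquad\|(1-f_n)g_n^{1/2}\Omega\|<\varepsilon_n.$$
Any $f_n$ that is zero can be replaced by a non-zero projection with $\varphi(f_n)<1/n$.

Put $\sigma_n=(1-f_n)\tau_n(\cdot)(1-f_n)$, and let $(x_n)$ be a small sequence of contractions. The sequence $(1-g_n)^{1/2}(1-f_n)x_n$ is small, and $x=g_n^{1/2}(1-f_n)x_n$ satisfies $\|x^*\Omega\|<\varepsilon_n$. So (1) and (N2) for $A$ give $\delta_a(x_n^*\sigma_n(a)x_n)\to0$. ∎

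We regard a closed right ideal $R\subseteq B_\infty$ as a Hilbert module, so that $\mathcal K(R)=\overline{RR^*}\subseteq B_\infty$.

**Lemma 1.5.** *Let $E\subseteq\mathcal N$ be a separable $C^*$-algebra with $\lim E=A$, and put $X=\overline{(E\cap\mathcal J)B_\infty}$. There is an $E$-invariant closed right ideal $Y\subseteq\overline{EB_\infty}$, orthogonal to $X$, such that $YY^*\subseteq\mathcal J$ and $Y\cong H\otimes\ell^2\otimes B_\infty$ with $E$ acting by $\pi\circ\lim$.*

*Proof.* By [KP, Proposition 1.7], there is an isometry $s\in B$ with $s^*bs$ as close as we like to $\varphi(b)1$, for $b$ in a given finite set. Multiply $s$ on the right by many isometries with orthogonal ranges, and keep those products whose range projections have small $\varphi$-value. Doing this in each coordinate gives isometries $\ell_1,\ell_2,\ldots\in B_\infty$ with
$$\ell_i\ell_i^*\in\mathcal J,\qquad \ell_i^*e\ell_j=\delta_{ij}\varphi(\lim e)1\quad(e\in E).$$
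Let $Y$ be the closed span of the sets $E\ell_jB_\infty$. The isomorphism sends $e\ell_jd$ to $(\lim e)\Omega\otimes\delta_j\otimes d$. Since $(E\cap\mathcal J)\ell_j=0$, we have $Y\perp X$. ∎

**Proposition 1.6.**

(i) *There is a good lift that is a unital $*$-homomorphism and has class $\iota_*\kappa$ in $KK(A,B_\infty)$.*

(ii) *Two good lifts that are unital $*$-homomorphisms with the same class are approximately unitarily equivalent, by unitaries in $1+\mathcal J$.*

*Proof.* (i) Take $\sigma$ and $f$ from Lemma 1.4, and apply Lemma 1.5 to $E=C^*(\sigma(A))$. Write $f=f'+f''$, with projections that are non-zero in every coordinate. Isometries with orthogonal ranges under $f''$ generate a right ideal $Y_0\cong\ell^2\otimes B_\infty$, on which $E$ acts as zero. Put $R=X\oplus Y\oplus Y_0$. Then $\mathcal K(R)\subseteq\mathcal J$ and $f'\mathcal K(R)=0$.

The action of $\sigma$ on $X$ is weakly nuclear. Its class in $KK^1(A,B_\infty)$ is the image of the class of
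$$0\to\mathcal K(X)\to E+\mathcal K(X)\to A\to0$$
under the inclusion $\mathcal K(X)\to B_\infty$. That inclusion factors through the middle term, so the class is zero. By (K1) there are $k(a)\in\mathcal K(R)$ such that $\Phi_0(a)=\sigma(a)+k(a)$ acts on $R$ as a weakly nuclear $*$-homomorphism. As $\mathcal K(R)$ acts faithfully on $R$, the map $\Phi_0:A\to\mathcal N$ is a $*$-homomorphism.

If $e$ runs through a quasi-central approximate unit of $\mathcal K(R)$, then $\Phi_0$ is the pointwise limit of
$$(1-e)^{1/2}\sigma(\cdot)(1-e)^{1/2}+e^{1/2}\Phi_0(\cdot)e^{1/2}.$$
The second term is nuclear, so $\Phi_0$ is good.

The corner $f'B_\infty f'$ is full and properly infinite. By (K3) there is a nuclear $*$-homomorphism $\theta$ into it such that the good lift $\Phi_1=\Phi_0+\theta$ has class $\iota_*\kappa$.

The projection $p=1-\Phi_1(1)$ lies in $\mathcal J$ and has $[p]=0$. So it lifts to projections $p_n$ with $[p_n]=0$ for large $n$. Choose non-zero projections $r_n\le1-p_n$ with $\varphi(r_n)\to0$. Since $r_n+p_n\sim r_n$ for large $n$, there is an isometry $v\in1+\mathcal J$ with $vv^*=1-p$. The lift $v^*\Phi_1(\cdot)v$ is as required.

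(ii) Apply Lemma 1.5 to $E=C^*(\Phi(A),\Psi(A))$, where $\Phi,\Psi$ are the lifts. On $X$ they form a weakly nuclear pair of class $[\Phi]-[\Psi]=0$, and on $Y$ both act as $\pi$. By (K2) there are unitaries $u\in1+\mathcal K(X\oplus Y)\subseteq1+\mathcal J$ for which $u\Phi(a)u^*-\Psi(a)$ is small as an operator on $X\oplus Y$. This difference lies in $\mathcal K(X\oplus Y)$, so it is equally small in $B_\infty$. ∎

A pair $(\mu,W)$ is *admissible* from $A$ to $B$ if $\mu:A\to B$ is a unital $*$-homomorphism, $W\in M$ is an isometry, and
$$\mu(a)W=Wa,\qquad\delta_a\big((1-WW^*)\mu(a)\big)=0$$
for all self-adjoint tuples $a$ in $A$. If $(\nu,W')$ is admissible from $B$ to $A$, then $(\nu\mu,W'W)$ is admissible, because
$$(1-W'WW^*W'^*)\nu\mu(a)=(1-W'W'^*)\nu(\mu(a))+W'(1-WW^*)\mu(a)W'^*.$$

**Lemma 1.7.**

(i) *There is an admissible pair $(\mu,W)$ from $A$ to $B$ with $[\iota\mu]=\iota_*\kappa$.*

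(ii) *Let $(\mu,W)$ be admissible from $A$ to $A$, with $[\iota\mu]=[\iota]$. Then there are unitaries $v_n\in A$ such that $\operatorname{Ad}v_n\circ\mu\to\mathrm{id}$ pointwise in norm and $v_nW\to1$ strongly.*

*Proof.* (i) Let $\Phi=(\Phi_n)$ be given by Proposition 1.6(i). Part (ii) of that proposition applies to any two subsequences of $\Phi$. Hence, given a finite set $F$ and $\varepsilon>0$, for all large $m$ and $n$ there is a unitary $v\in B$ with $\|(v-1)\Omega\|<\varepsilon$ and $\|v\Phi_m(a)v^*-\Phi_n(a)\|<\varepsilon$ on $F$.

Composing such unitaries, with summable tolerances, gives a subsequence $(n_k)$ and unitaries $W_k\in B$ with the following properties. The $W_k$ converge strongly to an isometry $W$, and $\operatorname{Ad}W_k\circ\Phi_{n_k}$ converges pointwise in norm to a unital $*$-homomorphism $\mu$. Then $\mu(a)W=Wa$ and $[\iota\mu]=\iota_*\kappa$. The sequence $x_k=W_k^*(1-WW^*)$ is small, and $x_k^*\Phi_{n_k}(a)x_k\to(1-WW^*)\mu(a)$ in norm. Since $\Phi$ is good, the pair is admissible.

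(ii) By the Wold decomposition and Kaplansky's theorem, there are unitaries $w_n\in A$ with $w_n\to W$ strongly. Then $w_n^*W\to1$ strongly, so $(w_n^*\mu(\cdot)w_n)$ is a lift. If $(x_n)$ is small, so is $x_n'=W^*w_nx_n$, and
$$\delta_a(x_n^*w_n^*\mu(a)w_nx_n)\le\delta_a(x_n'^*ax_n')\to0.$$
So this lift is good, and so is $\iota$. Apply Proposition 1.6(ii), and multiply suitable coordinates of the resulting unitaries by $w_n^*$. ∎

*Proof of Theorem 1.2.* Take admissible pairs $(\mu,W)$ and $(\nu,W')$ for $\kappa$ and $\kappa^{-1}$. Their composites satisfy the hypothesis of Lemma 1.7(ii). This remains so when $(\mu,W)$ is replaced by $(\operatorname{Ad}u\circ\mu,uW)$ for a unitary $u\in B$, and likewise for $(\nu,W')$.

We can therefore choose such perturbations $(\mu_k,W_k)$ and $(\nu_k,W'_k)$ alternately, so that the following hold to within $2^{-k}$:

- $\nu_k\mu_k$ fixes a finite set $F_k$, and $W_k'W_k$ fixes $\Omega$ and $W'_{k-1}\Omega$;
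- $\mu_{k+1}\nu_k$ fixes a finite set $G_k$, and $W_{k+1}W_k'$ fixes $\Omega$ and $W_k\Omega$.

Here the finite sets increase, have dense unions, and satisfy $\mu_k(F_k)\subseteq G_k$ and $\nu_k(G_k)\subseteq F_{k+1}$.

Then $\mu_k$ and $\nu_k$ converge pointwise in norm, and $W_k$ and $W'_k$ converge strongly to isometries $U$ and $U'$. Since $U'U\Omega=\Omega$, the isometry $U$ is unitary and $U'=U^*$. Thus $UaU^*=\lim\mu_k(a)\in B$ and $U^*bU=\lim\nu_k(b)\in A$. Finally, $\iota$ is injective on $K$-theory, so $\mu$ and $\lim\mu_k$ induce $\kappa_*$. ∎

## §2. An entropy estimate

Let $I$ be a countable set with at least two elements. For $i\in I$ let $A_i\ne\mathbb C$ be a separable unital nuclear $C^*$-algebra with a faithful state $\varphi_i$. Assume that $\varphi_i$ is also faithful on the G.N.S. von Neumann algebra $M_i$. This holds, for instance, for faithful traces and for KMS states with faithful G.N.S. representation. Put
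$$(\mathfrak A,\varphi)=\mathop{*}_{i\in I}(A_i,\varphi_i)\ \subseteq\ (M,\varphi)=\mathop{*}_{i\in I}(M_i,\varphi_i).$$

Let $Q_k$ be the projection of $H=L^2(M,\varphi)$ onto the words of length $k$. By [RX] there are normal maps $P_k:M\to M$ with $P_k(x)\Omega=Q_kx\Omega$ and $\|P_k\|\le4k+1$. For $0<r<1$ the map $R_r=\sum r^kP_k$ is unital and c.p. The same holds for the commutant $M'$, which is the free product of the $M_i'$.

Let $s(f)$, for $f\in L^2_{\mathbb R}([0,1]\times I)$, be a semicircular system free from $M$. Let $N$ be the von Neumann algebra generated by $M$ and this system, with its free product state $\varphi$. Let $\mathfrak N$ be the $C^*$-algebra generated by $\mathfrak A$ and the $s(f)$. Let $N_t$ be generated by $M$ and the $s(f)$ with $f$ supported in $[0,t]\times I$, and let $E_t:N\to N_t$ be the $\varphi$-preserving expectation. So $N_0=M$ and $N_1=N$.

For a normal positive functional $\psi$ on $N$ put
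$$h(\psi)=S(\psi\,\|\,\psi\circ E_0),$$
where $S$ is Araki's relative entropy. For a vector $\zeta$ in a normal representation of $N$, let $\psi_\zeta$ be its vector functional, and put $h(\zeta)=h(\psi_\zeta)$. An *$N$-test* is a test in which the representation of $M$ is extended to a normal representation of $N$ that still commutes with the $y_j$.

**Theorem 2.1.** *For $k\in\mathbb N$ and $c>0$ there is a constant $L$ with the following property. Let $a$ be a $k$-tuple of self-adjoint contractions in $\mathfrak A$, let $(K,y)$ be an $N$-test for $a$, and put $T=\sum a_jy_j$. Then $h(\zeta)\le L\|\zeta\|^2$ for every $\zeta$ in the spectral subspace of $T$ for $[c,\infty)$.*

The proof needs two lemmas.

**Lemma 2.2.** *The inclusions $\mathfrak A\subseteq M$ and $\mathfrak N\subseteq N$ satisfy (N1), with $\varphi$-preserving maps.*

*Proof.* We first find normal, finite rank, $\varphi_i$-preserving unital c.p. maps $M_i\to A_i$ that converge pointwise in norm to the identity on $A_i$.

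Write $A_i^{**}=M_i\oplus M_i^s$, where $\varphi_i$ vanishes on $M_i^s$. A vector in $L^2(M_i)\otimes\ell^2$ is *bounded* if its functional is dominated by a multiple of $\varphi_i$. Bounded vectors form a dense subspace. Consider the maps
$$\nu(x)=\sum_{l,m}\langle x\eta_m,\eta_l\rangle b_l^*b_m\qquad(x\in M_i),\tag{2}$$
with finitely many vectors $\eta_l$ and elements $b_l\in A_i^{**}$. Let $\mathcal V$ be the convex set of those $\nu$ for which the $\eta_l$ are bounded, $\nu(1)\le1$ and $\varphi_i\nu\le\varphi_i$. We claim that $A_i\to A_i^{**}$ is a point-weak$^*$ limit of maps in $\mathcal V$. The two summands can be treated separately.

For $M_i^s$ the condition on $\varphi_i$ is empty, and the claim follows from nuclearity. Since $M_i$ is semidiscrete, its identity map is a point-weak$^*$ limit of contractions (2) with $b_l\in M_i$. By convexity we may assume that $\chi=(\varphi_i\nu-\varphi_i)_+$ tends to $0$ in norm. Sakai's Radon–Nikodym theorem gives $0\le g\le1$ with $\varphi_i=(\varphi_i+\chi)(g\cdot g)$. Then $\varphi_i\nu((1-g)^2)\le\|\chi\|$. So the maps $\nu(g\cdot g)$ still converge to the identity, and they satisfy $\varphi_i\nu(g\cdot g)\le\varphi_i$. Written in the form (2) with linearly independent $b_l$, they have bounded $\eta_l$, because the matrix $(\varphi_i(b_l^*b_m))$ is invertible. This proves the claim.

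Given $\nu\in\mathcal V$, take the $\eta_l$ orthonormal, and approximate the column $(b_l)$ strongly by contractive columns over $A_i$. As the $\eta_l$ are bounded, the new maps satisfy $\varphi_i\nu\le(1+\varepsilon)\varphi_i$. Rescaling and convexity now give $A_i$-valued maps in $\mathcal V$ that converge pointwise in norm on $A_i$. Adding
$$x\mapsto\frac{(\varphi_i-\varphi_i\nu)(x)}{1-\varphi_i\nu(1)}\,(1-\nu(1)),$$
when the denominator is non-zero, makes them unital and state preserving.

Use such maps for finitely many $i$, and $\varphi_i(\cdot)1$ for the others. Let $\Phi:M\to M$ be their free product, which is normal, unital and c.p. [BD]. Each $P_k\Phi$ is a normal finite rank map into $\mathfrak A$, and $R_r\Phi=\sum r^kP_k\Phi$ converges in norm. A suitable sequence of maps $R_r\Phi$ therefore satisfies (N1); strong convergence on $M$ follows because they preserve $\varphi$. The algebra $\mathfrak N$ is a free product of the same kind, so the same argument applies to it. ∎

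We use the following facts on relative entropy; see [OP, Chapter 5]. The function $h$ is non-negative, positively homogeneous, subadditive and lower semicontinuous. If $\psi$ and $\chi=\chi E_0$ are states and $\psi\le\lambda\chi$, then $h(\psi)\le\log\lambda$. If $\psi=\psi_1+\dots+\psi_p$, then
$$\sum_jh(\psi_j)\le h(\psi)+\|\psi\|\log p.\tag{3}$$
Indeed, Donald's identity gives $\sum S(\psi_j\|\psi E_0)\le h(\psi)$, while the chain rule gives
$$S(\psi_j\|\psi E_0)=h(\psi_j)+S(\psi_jE_0\|\psi E_0)\ge h(\psi_j)+\|\psi_j\|\log\frac{\|\psi_j\|}{\|\psi\|}.$$

Let $0=t_0<\dots<t_m=1$. By the chain rule, $h(\psi)=\sum_lS(\psi E_{t_{l+1}}\|\psi E_{t_l})$. Apply Kosaki's variational formula [OP, Theorem 5.11] to each term, writing his variable as $\frac u{1+u}+z(u)$. This gives
$$h(\psi)=\sup_Z\big(2\beta(\psi,Z)-q(\psi,Z)\big),\tag{4}$$
where $Z=(z_l)$ ranges over families of compactly supported step functions $z_l:(0,\infty)\to N_{t_{l+1}}$, and
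$$\beta(\psi,Z)=\sum_l\int\operatorname{Re}(\psi-\psi E_{t_l})(z_l)\frac{du}{u(1+u)},$$
$$q(\psi,Z)=\sum_l\int\Big(\psi(z_l^*z_l)+u^{-1}\psi E_{t_l}(z_lz_l^*)\Big)\frac{du}u.$$

Let $\|Z\|_\psi^2$ be the expression $q(\psi,Z)$ with $\psi(z_l^*z_l)$ replaced by $\psi E_{t_l}(z_l^*z_l)$. Put
$$F(\psi,Z)=2\beta(\psi,Z)-\|Z\|^2_\psi,\qquad h^\circ(\psi)=\sup_ZF(\psi,Z).$$
Subtracting $E_{t_l}z_l$ from $z_l$ does not decrease $F$. So from now on we take only *centred* families, those with $E_{t_l}z_l=0$. Comparing with (4), we obtain
$$|h^\circ(\psi)-h(\psi)|\le\varepsilon h(\psi)\quad\text{if}\quad\pm(\psi E_{t_{l+1}}-\psi E_{t_l})\le\varepsilon\,\psi E_{t_l}\text{ for all }l.\tag{5}$$

For an $N$-test $(K,y)$ let $C=C^*(1,y)$. Let $J$ be the modular conjugation of $N$. Call $\eta_0\in K$ *regular* if there is a c.p. map $\theta:C\to J\mathfrak NJ$ with $\langle xc\eta_0,\eta_0\rangle=\langle x\theta(c)\Omega,\Omega\rangle$ for $x\in N$ and $c\in C$.

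**Lemma 2.3.** *There is a universal constant $L_0$ with the following property. Let $\eta_0$ be regular and $\eta\in(\mathfrak A\odot C)\eta_0$. Let $x=\sum_{j=1}^pu_j\otimes c_j$, with unitaries $u_j\in\mathfrak A$ and contractions $c_j\in C$. Then*
$$h(x\eta)^{1/2}\le\|x\|_{\min}\,h(\eta)^{1/2}+L_0p^3\|\eta\|.$$

*Proof.* Assume $\|\eta\|=1$. We first show that fine partitions satisfy the hypothesis of (5).

For $w\in\mathfrak N$ the map $t\mapsto E_t(w)$ is norm continuous. To see this for a word $w$, split each $s(f)$ into its parts before and after $t$. Then $E_t(w)$ is a finite sum, over non-crossing pairings of the later parts, of terms that are norm continuous in $t$.

Let $\zeta=\sum_lb_ld_l\eta_0$, with $b_l\in\mathfrak A$ and $d_l\in C$, and write $\theta(d_l^*d_m)=Jw_{lm}J$. Then
$$\psi_\zeta E_t(v)=\sum_{l,m}\langle v\,JE_t(w_{lm})J\,b_m\Omega,b_l\Omega\rangle\qquad(v\in N).$$
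Let $\psi_0$ be the state proportional to the sum of the functionals $\varphi(b^*\cdot b)$, over $b=1$ and all the $b_l$ used for $\zeta=\eta$ and $\zeta=x\eta$. It satisfies $\psi_0=\psi_0E_0$. For these two vectors, $\psi_\zeta$ is dominated by a multiple of $\psi_0$. Moreover, for each $\varepsilon>0$ we have $\pm(\psi_\zeta E_t-\psi_\zeta E_s)\le\varepsilon\psi_0$ when $|t-s|$ is small.

Consider the $p+3$ functionals
$$\psi_0,\qquad\chi_1=\psi_\eta+\psi_0,\qquad\chi_2=\psi_{x\eta}+\psi_0,\qquad\chi_1(u_j^*\cdot u_j)\quad(1\le j\le p),$$
and their sum $\chi$. All have finite $h$. By (5) there is a partition for which $|h^\circ-h|\le1$ on all of them.

Choose a centred $Z$ with $F(\chi,Z)\ge h^\circ(\chi)-1$. Since $F$ is linear in its first variable, (3) shows that $F(\psi,Z)\ge h^\circ(\psi)-\Delta$ for each of the $p+3$ summands $\psi$, where
$$\Delta=\|\chi\|\log(p+3)+p+5=O(p^3).$$

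Now $F(\psi,Z)=\|Z_\psi\|_\psi^2-\|Z-Z_\psi\|_\psi^2$ for a vector $Z_\psi$ in the real Hilbert space completion, and $\|Z_\psi\|_\psi^2=h^\circ(\psi)$. Also $F(\chi_1(u_j^*\cdot u_j),Z)=F(\chi_1,u_j^*Zu_j)$, and $h^\circ(\psi_0)=0$. Hence
$$\|Z\|_{\psi_0}\le\Delta^{1/2},\qquad\big|\,\|Z\|_{\chi_i}-h^\circ(\chi_i)^{1/2}\big|\le\Delta^{1/2},\qquad\|u_j^*Zu_j-Z\|_{\chi_1}\le2\Delta^{1/2}.\tag{6}$$

Let $K_l$ be the Hilbert space obtained from $(N_{t_{l+1}}\cap\ker E_{t_l})\odot K$ with the inner product $\langle z\otimes\zeta,z'\otimes\zeta'\rangle=\langle E_{t_l}(z'^*z)\zeta,\zeta'\rangle$. The algebra $N_{t_{l+1}}$ is the free product of $N_{t_l}$ with the algebra of the increments. Therefore $K_l\cong L^2(N_{t_l})\otimes\mathcal H_l\otimes K$ for some Hilbert space $\mathcal H_l$, with $\mathfrak A$ acting on the first factor and $C$ on the last. So $x$ acts on $K_l$ with norm at most $\|x\|_{\min}$.

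For $\zeta\in K$ put
$$V_Z\zeta=\big(z_l(u)\otimes\zeta,\ u^{-1/2}z_l(u)^*\otimes\zeta\big)_{l,u}\in\bigoplus_lL^2\big(du/u;\,K_l\oplus K_l\big).$$
Then $\|V_Z\zeta\|=\|Z\|_{\psi_\zeta}$, and $V_Z$ commutes with $C$. Furthermore $V_Zu_j\eta=u_jV_{u_j^*Zu_j}\eta$. Consequently
$$\|Z\|_{\psi_{x\eta}}\le\|x\|_{\min}\|Z\|_{\psi_\eta}+\sum_j\|u_j^*Zu_j-Z\|_{\psi_\eta}.\tag{7}$$

Subadditivity gives $h^\circ(\chi_1)\le h(\eta)+1$, and (3) gives $h(x\eta)\le h^\circ(\chi_2)+\Delta$. Combining these with (6) and (7), we get
$$h(x\eta)^{1/2}\le\|x\|_{\min}\big(h(\eta)^{1/2}+1+\Delta^{1/2}\big)+(2p+3)\Delta^{1/2}.$$
Since $\|x\|_{\min}\le p$, the lemma follows. ∎

*Proof of Theorem 2.1.* We may assume $c<k$. For $t\in[-k,k]$, let $f_j(t)$ be the probability of at least $(\frac12+\frac c{4k})d_j$ successes in $d_j$ independent trials, each with success probability $(t+k)/2k$. By Hoeffding's inequality we can take $d_j=O(\log(j+1))$ so that these polynomials satisfy
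$$0\le f_j\le1,\qquad f_j\le\tfrac12\ \text{ on }[-k,0],\qquad f_j\ge1-\tfrac1{4j^2}\ \text{ on }[c,k].$$

The element $x_j=f_j(\sum a_l\otimes y_l)$ has $\|x_j\|_{\min}\le\frac12$. Each $a_l$ is an average of two unitaries, so $x_j$ has the form required in Lemma 2.3, with $p_j\le(4k+2)^{d_j}$ terms. This bound is polynomial in $j$, so $L_1=L_0\sum_j2^{1-j}p_j^3$ is finite. For a regular unit vector $\eta$, repeated use of the lemma gives
$$h(x_1\cdots x_m\eta)^{1/2}\le2^{-m}h(\eta)^{1/2}+L_1.\tag{8}$$

Next let $\eta\in K$ be a unit vector with $\psi_\eta\le\lambda\varphi$ for some $\lambda$. There is a c.p. map $\theta:C\to N'$ with $\theta(1)\le\lambda$ and $\langle vc\eta,\eta\rangle=\langle v\theta(c)\Omega,\Omega\rangle$. Put $\theta_n=J\Lambda_n(J\theta(\cdot)J)J$, with $\Lambda_n:N\to\mathfrak N$ from Lemma 2.2. The G.N.S. representation of $v\otimes c\mapsto\langle v\theta_n(c)\Omega,\Omega\rangle$ is an $N$-test for $a$, and its cyclic vector $\eta_n$ is a regular unit vector with $h(\eta_n)\le\log\lambda$.

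For fixed $x\in\mathfrak A\odot C$ we have $\psi_{x\eta_n}\to\psi_{x\eta}$ in norm. By lower semicontinuity, (8) holds for $\eta$ with $\log\lambda$ in place of $h(\eta)$ on the right. Letting $m\to\infty$ gives
$$h(g(T)\eta)\le L_1^2\|\eta\|^2,\qquad\text{where }g=\prod_jf_j.$$
Vectors dominated by a multiple of $\varphi$ are dense in $K$, so this holds for every $\eta\in K$. Since $g\ge\frac12$ on $[c,k]$, we may take $L=4L_1^2$. ∎

## §3. Classification of free products

Let $\mathfrak A\subseteq M$ be as in §2. Let $\mathfrak B\subseteq M_{\mathfrak B}$ be a second free product of this kind, possibly over a different index set.

**Theorem 3.1.** *Suppose that $\mathfrak A$ and $\mathfrak B$ are purely infinite and simple.*

(i) *Every isomorphism $\mathfrak A\to\mathfrak B$ extends to an isomorphism $M\to M_{\mathfrak B}$.*

(ii) *Let $\Theta:M\to M_{\mathfrak B}$ be an isomorphism, and let $\kappa\in KK(\mathfrak A,\mathfrak B)$ be invertible with $\kappa_*[1]=[1]$. There is a unitary $U\in M_{\mathfrak B}$ such that $\operatorname{Ad}U\circ\Theta$ restricts to an isomorphism $\mathfrak A\to\mathfrak B$ inducing $\kappa_*$.*

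*In particular, $\mathfrak A\cong\mathfrak B$ if and only if $\mathfrak A$ and $\mathfrak B$ are unitally $KK$-equivalent and $M\cong M_{\mathfrak B}$.*

This will follow from Theorem 1.2 and the next result, for which pure infiniteness is not needed.

**Theorem 3.2.** *The subalgebra $\mathfrak A\subseteq M$ is nuclear at infinity.*

Fix a free ultrafilter, and take all limits along it. For normal $M$-modules $K_n$, let $\mathcal S_M$ be the closed subspace of their Hilbert space ultraproduct spanned by the vectors $(x_n\zeta_n)$, where $(x_n)$ is a small sequence in $M$ and $(\zeta_n)$ is bounded.

By functional calculus and a diagonal argument, every vector in $\mathcal S_M$ has the form $(q_n\zeta_n)$ for a small sequence of projections. The projection onto $\mathcal S_M$ commutes with $M$, and with bounded sequences of $M$-module maps. We define $\mathcal S_N$ in the same way for $N$-modules.

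When all $K_n$ equal $H$, write $\mathcal S$ for $\mathcal S_M$. Then
$$\mathcal S=\{(w_n\Omega):(w_n)\text{ bounded in }M'\}^\perp.\tag{9}$$
One inclusion is clear. For the other, write $\zeta_n=v_n\xi_n$, with $\xi_n$ in the positive cone and $v_n\in M'$ a partial isometry. Orthogonality gives $\langle\xi_n,\Omega\rangle\to0$. By the Powers–Størmer inequality, the functional of $\zeta_n$ is then asymptotically orthogonal to $\varphi$, so $(\zeta_n)\in\mathcal S$.

Since $P_k$ is bounded on $M'$, (9) shows that $Q_k$ commutes with the projection onto $\mathcal S$. Let $\mathcal S_0$ be the closed span of the spaces $Q_k\mathcal S$, for $k\ge0$.

**Lemma 3.3.** *Let $(H,y_n)$ be tests for a self-adjoint tuple $a$ in $\mathfrak A$, and let $\xi=(\xi_n)\in\mathcal S_0$. Then $\lim_n\sum_j\langle a_jy_{j,n}\xi_n,\xi_n\rangle\le0$.*

*Proof.* Let $e_i$ be the projection of $H$ onto the words whose first letter has index $i$. The algebra $\mathcal C=C^*(\mathfrak A,e_i:i\in I)$ is the reduced free product of the algebras $A_i+\mathcal K(L^2(A_i))$ with respect to pure states. Hence it is nuclear [BO, §4.8].

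The Khintchine inequality of [RX] compares the norm of a sum of reduced words of length $k$ with the maximum of $2k+1$ norms. In each of these, an initial segment of the letters is placed in a column space, a final segment in a row space, and at most one letter lies between. Selecting the index of the last letter is contractive for each of these norms. So is pairing the first $l$ letters with a unit vector, whenever those letters lie in the column space. Applied to $M'$, this gives constants $L_k$ such that, for $w\in P_k(M')$:

(a) $e_iw\Omega=w'\Omega$ for some $w'\in M'$ with $\|w'\|\le L_k\|w\|$;

(b) if $l\le k$ and $\zeta\in Q_lH$, then $Q_{k-l}w^*\zeta=w''\Omega$ for some $w''\in M'$ with $\|w''\|\le L_k\|w\|\|\zeta\|$.

The passage from finite sums of words to $P_k(M')$ uses Kaplansky's theorem and the normality of $P_k$.

By (a) and (9), $e_i$ preserves $\mathcal S_0$. So do $\mathfrak A$ and all bounded sequences $(w_n)$ in $P_k(M')$. A word of $M'$ acts at the right-hand end of a tensor, and changes the index of the first letter only after annihilating the whole tensor. Hence
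$$[e_i,w_n]=\sum_{l=0}^k[e_i,Q_lw_nQ_{k-l}].$$
By (b) and (9), the sequence $(Q_lw_nQ_{k-l})$ vanishes on $\mathcal S$. Therefore $(w_n)$ commutes with $\mathcal C$ on $\mathcal S_0$.

Fix $r<1$. Summing over $k$, we see that the operators $Y_j=(R_r(y_{j,n}))_n$ commute with $\mathcal C$ on $\mathcal S_0$. As $R_r$ is c.p., $\sum a_j\otimes Y_j\le0$ in the minimal tensor product. Since $\mathcal C$ is nuclear, $\sum\langle a_jY_j\xi,\xi\rangle\le0$.

Finally, $\xi$ and $a_j\xi$ are norm limits of vectors of bounded length. For a contraction $y\in M'$ we have
$$\|Q_{\le m}(y-R_ry)Q_{\le m}\|\le\sum_{k\le2m}(1-r^k)(4k+1),$$
where $Q_{\le m}=\sum_{k\le m}Q_k$. Now let $r\to1$. ∎

Let $s_i$ be the semicircular element corresponding to the indicator function of $[0,1]\times\{i\}$. The algebra $N$ is the free product over $i$ of the algebras generated by $M_i$ and the semicircular elements of index $i$. Following [IPP], let $\alpha_t$ be the $\varphi$-preserving automorphism of $N$ that acts on the $i$th of these algebras by $\operatorname{Ad}\exp(\sqrt{-1}\,ts_i)$.

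Then $\|\alpha_t(a)-a\|\to0$ as $t\to0$, for $a\in\mathfrak A$. Expanding a reduced word gives
$$E_0\alpha_t|_M=R_{r(t)},\qquad r(t)=|\varphi(\exp(\sqrt{-1}\,ts_i))|^2,$$
and $0<r(t)<1$ for small $t\ne0$.

**Lemma 3.4.** *Fix $0<r<1$. For $\rho\in M_*^+$ with $\|\rho\|\le1$, let $\xi_\rho$ be the vector in the positive cone that represents $\rho\circ R_r$. Then $\|(1-Q_{\le m})\xi_\rho\|\to0$ as $m\to\infty$, uniformly in $\rho$.*

*Proof.* Let $x\in N$, and let $f=\langle\,\cdot\,\Omega,w\Omega\rangle$ with $w$ in the algebraic free product. Let $w_k$ be the part of $w$ of length $k$. The function
$$t\mapsto f(P_kE_0\alpha_t(x))=\langle x\Omega,\alpha_{-t}(w_k)\Omega\rangle$$
is entire of exponential type at most $4k$, and is bounded on $\mathbb R$ by $(4k+1)\|f\|\|x\|$. Such functionals $f$ are dense in $M_*$. So Bernstein's inequality gives $\|P_kE_0\alpha_t-P_kE_0\|\le4k(4k+1)|t|$. Summing over $k$, we get $\|R_rE_0\alpha_t-R_rE_0\|\le L_r|t|$ for some constant $L_r$.

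The vector $\xi_\rho$ lies in the positive cone of $L^2(N)$, where it represents $\rho R_rE_0$. Let $U_t$ be the canonical unitary implementing $\alpha_t$. The Powers–Størmer inequality gives
$$2\sum_k(1-r(t)^k)\|Q_k\xi_\rho\|^2=\|U_t\xi_\rho-\xi_\rho\|^2\le L_r|t|.$$
Choose $t\ne0$ small, and then $m$ with $r(t)^m\le\frac12$. ∎

*Proof of Theorem 3.2.* Condition (N1) is Lemma 2.2. Suppose that (N2) fails for a tuple $a$, which we may take to consist of contractions. Then there are $c>0$, tests $(K_n,y_n)$, a small sequence $(x_n)$, and vectors $\eta_n=x_n\eta_n'$ with $\|\eta_n\|,\|\eta'_n\|\le1$, such that
$$\sum_j\langle a_jy_{j,n}\eta_n,\eta_n\rangle\ge2c.$$
Fix a small $t>0$ with $\sum_j\|\alpha_t(a_j)-a_j\|\le c$.

Let $\widetilde K_n\supseteq K_n$ be the minimal Stinespring dilation of $E_0\alpha_{-t}:N\to M\to B(K_n)$. The commutant of $M$ in $B(K_n)$ acts on $\widetilde K_n$ and commutes with $N$. So $(\widetilde K_n,y_n)$ is an $N$-test for $a$. For $m\in M$, the element $\alpha_t(m)$ acts on $K_n$ as $m$ did originally.

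Let $T_n=\sum a_jy_{j,n}$ on $\widetilde K_n$, and put $T=(T_n)$ and $\eta=(\eta_n)$. Then $\langle T\eta,\eta\rangle\ge c$. Also $\eta\in\mathcal S_N$, since $\eta_n=\alpha_t(x_n)\eta_n'$. Both $\mathcal S_M$ and $\mathcal S_N$ reduce $T$, and $\mathcal S_M\subseteq\mathcal S_N$. Write
$$\eta=\eta^1+\eta^2,\qquad\eta^1\in\mathcal S_M,\quad\eta^2\in\mathcal S_N\ominus\mathcal S_M.$$
We obtain a contradiction by showing that $\langle T\eta^i,\eta^i\rangle\le0$ for $i=1,2$.

The restriction of $\psi_{\eta_n}$ to $M$ has the form $\rho_n\circ R_{r(t)}$. Let $\xi_n\in H$ be its vector in the positive cone. Let $V_n:H\to\widetilde K_n$ be the $M$-linear partial isometry with $V_n\xi_n=\eta_n$. If $\xi^1$ is the projection of $(\xi_n)$ onto $\mathcal S$, then $\eta^1=(V_n)\xi^1$. By Lemma 3.4, and because the $Q_k$ commute with that projection, $\xi^1\in\mathcal S_0$. Lemma 3.3, applied to the tests $(H,V_n^*y_nV_n)$, gives $\langle T\eta^1,\eta^1\rangle\le0$.

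Now let $g$ be a continuous function with compact support in $(0,\infty)$. Put $\zeta=g(T)\eta^2$, represented by $\zeta_n=g(T_n)\eta^2_n$. By Theorem 2.1 the numbers $h(\zeta_n)$ are bounded.

Since $\zeta\in\mathcal S_N$, there is a small sequence of projections $q_n\in N$ with $\psi_{\zeta_n}(q_n)\to\|\zeta\|^2$. The sequence $(E_0q_n)$ is small in $M$, and $\zeta\perp\mathcal S_M$, so $\psi_{\zeta_n}(E_0q_n)\to0$. By monotonicity of relative entropy,
$$h(\zeta_n)\ge\psi_{\zeta_n}(q_n)\log\frac{\psi_{\zeta_n}(q_n)}{\psi_{\zeta_n}(E_0q_n)}-\|\zeta_n\|^2.$$
This is bounded only if $\zeta=0$. Hence $g(T)\eta^2=0$ for all such $g$, and $\langle T\eta^2,\eta^2\rangle\le0$. ∎

*Proof of Theorem 3.1.* Reduced free products of countably many separable nuclear $C^*$-algebras are exact [D2] and $K$-nuclear ([Ge], [Ha]). So (ii) follows from Theorems 3.2 and 1.2, applied to $\Theta(\mathfrak A)$ and $\mathfrak B$.

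For (i), recall from [Ue] that a free product of two non-trivial von Neumann algebras with faithful normal states, not both of dimension two, is the direct sum of a finite dimensional algebra and a full factor not of type I. As $\mathfrak A$ and $\mathfrak B$ are purely infinite and simple, $M$ and $M_{\mathfrak B}$ are therefore non-injective factors.

Suppose that an isomorphism $\theta:\mathfrak A\to\mathfrak B$ does not extend. Then the factor representations $\mathfrak A\to M$ and $\theta:\mathfrak A\to M_{\mathfrak B}$ are disjoint. So there is a small sequence of contractions $x_n\in\mathfrak A$ with $\theta(x_n)\to1$ strongly.

By Theorem 3.2 and Lemma 1.3, the maps $a\mapsto x_n^*ax_n$ are, on each finite set, asymptotically close to c.p. maps that factor through matrix algebras. Hence the inclusion $\mathfrak B\to M_{\mathfrak B}$ is weakly nuclear. Since $\mathfrak B$ is exact, it is locally reflexive, and so $M_{\mathfrak B}$ is injective [BO, Chapter 9]. This is a contradiction. ∎

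**Corollary 3.5.** *Suppose that $\mathfrak A$ and $\mathfrak B$ are purely infinite and simple.*

(i) *If both satisfy the UCT, then $\mathfrak A\cong\mathfrak B$ if and only if $M\cong M_{\mathfrak B}$ and*
$$(K_0(\mathfrak A),[1],K_1(\mathfrak A))\cong(K_0(\mathfrak B),[1],K_1(\mathfrak B)).$$

(ii) *Extension of automorphisms gives a surjection $\operatorname{Aut}(\mathfrak A)\to\operatorname{Out}(M)$. Every element of its kernel that has the $KK$-class of the identity is approximately inner.*

*Proof.* Part (i) and the surjectivity follow from Theorem 3.1. If $\mu=\operatorname{Ad}W$ is in the kernel, then $(\mu,W)$ is admissible, and Lemma 1.7(ii) applies. ∎

The factor cannot be dropped from the invariant. Equip $\mathcal O_2$ with the quasi-free state of weights $(\lambda,1-\lambda)$, and form its infinite free power. This is purely infinite and simple [Ro], and its unital $KK$-type does not depend on $\lambda$ ([Ge], [Ha]). By [Ue], the $T$-invariant of its factor is $(2\pi/\log2)\mathbb Z$ for $\lambda=\frac12$ and $\{0\}$ for $\lambda=\frac13$. So these two $C^*$-algebras are not isomorphic.
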